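\documentclass[11pt,a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Tree}{\mathcal{T}}
\newcommand{\Jf}{\mathfrak{J}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\mat}[4]{\left[\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right]}
\DeclareMathOperator{\SL}{SL}
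\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\pind}{i}

\begin{document}

\begin{abstract}
The Lazebnik--Ustimenko graphs $D(k,q)$ are $q$-regular bipartite graphs of large girth, defined by explicit equations over $\F_q$. Ustimenko conjectured that their eigenvalues other than $\pm q$ have absolute value at most $2\sqrt q$. We prove this for all $k$ and $q$. The adjacency operator of $D(k,q)$ is identified with an intertwining operator of the kind that Crisp, Meir and Onn used to define their variant of Harish-Chandra induction. The conjecture then becomes a bound on the angle between two spaces of invariants in a representation of an Iwahori subgroup, and we deduce a family of such bounds from Drinfeld's theorem on the Ramanujan conjecture. For $q=3$ and $q=4$, where the conjectured inequality is vacuous, a second argument shows that the components of $D(k,q)$ are still expanders. It follows that they have logarithmic diameter for every $q\geq3$. The second argument gives a spectral gap, uniform over all moduli, for every finitely generated subgroup of $\SL_2(\F_q[t])$ of sufficiently fast growth.
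\end{abstract}

\title[The spectrum of the Lazebnik--Ustimenko graphs]{Angles between root subgroups and the spectrum of the Lazebnik--Ustimenko graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{Overview}

Let $q$ be a prime power and let $k\geq 2$. The bipartite graph $D(k,q)$ of Lazebnik and Ustimenko \cite{LU} has as its vertices two copies of $\F_q^k$, whose elements are called points and lines. A point $p$ is adjacent to a line $l$ when
\begin{equation}\label{eq:D}
l_i-p_i=c_i(p,l)\quad (2\leq i\leq k),\qquad\text{where}\qquad
c_i(p,l)=\begin{cases}
p_1l_{i-1}& i=2,3,\\
l_1p_{i-2}& i\geq4,\ i\equiv 0,1 \bmod 4,\\
p_1l_{i-2}& i\geq4,\ i\equiv 2,3 \bmod 4.
\end{cases}
\end{equation}
The other sign conventions found in the literature give isomorphic graphs. Each vertex has exactly one neighbour with any prescribed first coordinate, so $D(k,q)$ is $q$-regular. Its girth is at least $k+4$. Its connected components are all isomorphic to one graph $CD(k,q)$, and these graphs give the standard general lower bound for the number of edges in a graph of given order and girth \cite{LUW}.

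Let $\lambda(k,q)$ be the largest absolute value of an eigenvalue of $D(k,q)$ other than $\pm q$. The following conjecture is discussed in \cite{LSW, MSW, GT}.

\begin{conjecture}[Ustimenko]\label{conj}
For all $k$ and $q$ one has $\lambda(k,q)\leq 2\sqrt q$.
\end{conjecture}

By the Alon--Boppana theorem, no infinite family of connected $q$-regular graphs can have a bound smaller than $2\sqrt{q-1}$. The conjecture thus asserts that the graphs $CD(k,q)$ are very nearly optimal expanders.

We use the language of Crisp, Meir and Onn \cite{CMO}, who built on work of Dat \cite{Dat}. Let $U$ and $V$ be subgroups of a finite group $G$, with averaging idempotents $e_U$ and $e_V$. Those authors study the operator $\C[G/U]\to\C[G/V]$ given by averaging over $V$, without requiring that $U$ and $V$ be factors in an Iwahori decomposition of any group. They control this operator by regarding $2e_U-1$ and $2e_V-1$ as generators of a dihedral group. This produces an operator $z_M$ on each representation $M$ of $G$, whose eigenvalues are the squared cosines of angles between $M^U$ and $M^V$.

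We show that the adjacency operator of $D(k,q)$ is such an averaging operator. The group $G$ is a finite quotient of the pro-unipotent radical of the Iwahori subgroup of $\GL_2(\F_q[[t]])$, and the subgroups are the first members of the two towers
\begin{equation}\label{eq:towers}
U_a=\left\{\left.\begin{bmatrix}1&c\\0&1\end{bmatrix}\ \right|\ c\in\F_q[t],\ \deg c<a\right\},\qquad
V_b=\left\{\left.\begin{bmatrix}1&0\\tc&1\end{bmatrix}\ \right|\ c\in\F_q[t],\ \deg c<b\right\}.
\end{equation}
At the top of the towers one has a genuine Iwahori decomposition, and there $z_M$ is a known ratio of dimensions. Conjecture \ref{conj} is a statement about $z_M$ at the bottom. We treat all levels together, using the fact that the groups \eqref{eq:towers} are the stabilisers of the vertices along a line in a Bruhat--Tits tree.

\subsection{Description of the main results}

Let $\Sigma=\SL_2(\F_q[t])$, and let $\Delta\subset\Sigma$ be the subgroup of matrices that are upper unitriangular modulo $t$. A \emph{congruence representation} of either group is a finite-dimensional unitary representation that is trivial on some principal congruence subgroup. The following estimate is proved in Section \ref{sec:tree}.

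\begin{theorem}\label{thm:angles}
Let $M$ be a congruence representation of $\Delta$, and let $a,b\geq1$. Every eigenvalue $z\neq1$ of the operator $z_M$ associated to the pair $(U_a,V_b)$ satisfies
\[
z\leq\frac1q\left(1+\frac1a\right)\left(1+\frac1b\right).
\]
\end{theorem}

The case $a=b=1$, together with the description of $D(k,q)$ in Section \ref{sec:model}, settles the conjecture.

\begin{theorem}\label{thm:main}
For every $k\geq2$ and every prime power $q$ one has $\lambda(k,q)\leq2\sqrt q$.
\end{theorem}

The bound cannot be lowered. In Section \ref{sec:sharp} we show that for infinitely many $q$ it is an equality for all $k\geq4$.

Theorem \ref{thm:main} gives no information when $q\leq4$, since then $2\sqrt q\geq q$. For $q=2$ the graphs are unions of cycles. In Section \ref{sec:thin} we handle $q=3$ and $q=4$ by means of a general result on subgroups of $\Sigma$. The \emph{degree} of a matrix in $\Sigma$ is the largest degree of its entries. For fixed $q$, the number of elements of $\Sigma$ of degree $n$ grows like $q^{2n}$.

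\begin{theorem}\label{thm:thin}
Let $S$ be a finite symmetric multiset in $\Sigma$, generating a subgroup $\Gamma$. Suppose that for some $n\geq1$ the group $\Gamma$ has more than $4nq^{n+3}$ elements of degree $n$. Then there is an $\varepsilon>0$ such that the operator $|S|^{-1}\sum_{s\in S}s$ has no eigenvalue in $(1-\varepsilon,1)$ in any congruence representation of $\Sigma$.
\end{theorem}

In particular, the Cayley graphs of the images of $\Gamma$ in the groups $\SL_2(\F_q[t]/(f))$ have a spectral gap that is uniform over all nonconstant polynomials $f$.

\begin{corollary}\label{cor:expanders}
For each $q\geq3$ one has $\sup_k\lambda(k,q)<q$, so that the graphs $CD(k,q)$ form a family of expanders. Moreover, there is an absolute constant $C$ such that for all $k\geq2$ and all $q\geq3$ the diameter of $CD(k,q)$ is at most $C\log_{q-1}N$, where $N$ is its number of vertices.
\end{corollary}

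The second assertion confirms the conjecture on logarithmic diameter recorded in \cite{LSW}. We do not make the spectral gap explicit for $q=3$ and $q=4$.

\subsection{Related work}

Earlier work on Conjecture \ref{conj} computes the spectrum for one value of $k$ at a time. The cases $k=2,3$ are in \cite{LLW}. The case $k=4$ is due to Moorhouse, Sun and Williford \cite{MSW}, and the case $k=5$ with $q$ odd to Gupta and Taranchuk \cite{GT}. The last two papers combine representations of finite $p$-groups with bounds for exponential sums. We know of no earlier proof of a spectral gap that is uniform in $k$.

The equations \eqref{eq:D} were originally suggested by the affine Lie algebra of type $\widetilde A_1$. The matrix model of Section \ref{sec:model} is a group-theoretic form of that connection. The decomposition of a space under two orthogonal projections goes back to Jordan (see \cite{Halmos}); we use it in the form given in \cite{CMO}.

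The deep input to our proofs is Drinfeld's theorem \cite{Drinfeld}. Morgenstern \cite{Mor1} expressed that theorem as a bound for the infinite weighted quotients of the tree by congruence subgroups. In \cite{Mor2} he obtained bounded concentrators by keeping two layers of such a quotient. Our argument for $a=b=1$ uses the same device, and what is new in that case is that it applies to $D(k,q)$.

Theorem \ref{thm:thin} is a case of super-approximation in positive characteristic. Bradford \cite{Bradford}, and Longo and Salehi Golsefidy \cite{LSG}, prove results of this kind with no growth hypothesis, for restricted families of square-free moduli. Those families do not include the moduli $t^n$ needed here. The strategy of comparing a large subgroup with the ambient lattice, and of exploiting the large dimension of congruence representations, is due to Gamburd \cite{Gamburd}, following Sarnak and Xue \cite{SX}. We make the comparison by applying Drinfeld's bound to the endomorphisms of a representation.

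\section{Notation, definitions, and basic properties}\label{sec:basic}

This section recalls the operator $z_M$ from \cite{CMO} and relates it to the spectra of coset graphs.

\subsection{Notation}

All representations are complex, finite-dimensional and unitary. For a finite subgroup $H$ we let $e_H=|H|^{-1}\sum_{h\in H}h$, which acts on a representation $M$ as the orthogonal projection onto the invariants $M^H$. For a finite group $G$ we write $\Hc(G)$ for the space of functions on $G$, on which $G$ acts by right translation. The stabiliser in a group $G$ of a point $x$ is denoted $G(x)$.

We put $R=\F_q[t]$. For a nonconstant $f\in R$ we let $\Sigma_f$ be the kernel of the reduction map $\Sigma\to\SL_2(R/fR)$. This map is surjective, because its target is generated by elementary matrices.

\subsection{Pairs of subgroups}

Let $U$ and $V$ be finite subgroups of a group acting on $M$. The unitary involutions $2e_U-1$ and $2e_V-1$ make $M$ a representation of the infinite dihedral group. Hence $M$ is an orthogonal sum of lines and planes that are stable and irreducible under $e_U$ and $e_V$. On each line the two idempotents act by $0$ or $1$. On each plane $W$ they are the projections onto two lines meeting at an angle $\theta_W\in(0,\pi/2)$.

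\begin{definition}[{\cite[Proposition 2.13 and Remark 2.14]{CMO}}]
The operator $z_M$ acts as the identity on each of the lines in this decomposition, and as the scalar $\cos^2\theta_W$ on each of the planes $W$. We write $Z(M;U,V)$ for the set of its eigenvalues other than $1$.
\end{definition}

Equivalently, $Z(M;U,V)$ is the set of eigenvalues of $e_Ue_V$ other than $0$ and $1$. The set attached to a direct sum is therefore the union of the sets attached to the summands.

\begin{lemma}\label{lem:dihedral}
Let $Z=Z(M;U,V)$.
\begin{enumerate}[\rm(1)]
\item For each $z\in Z$ there are unit vectors $m\in M^U$ and $m'\in M^V$ with $\langle m,m'\rangle=\sqrt z$.
\item For each $z\in Z$, the number $\frac12(1+\sqrt z)$ is an eigenvalue of $\frac12(e_U+e_V)$.
\item Apart from $0$ and $\pm1$, the eigenvalues of the operator $(m,m')\mapsto(e_Um',e_Vm)$ on $M^U\oplus M^V$ are the numbers $\pm\sqrt z$ for $z\in Z$.
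\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to consider one summand of the decomposition. A line contributes nothing to $Z$, and contributes only the eigenvalues $0$ and $\pm1$ in (3). In a plane $W$, choose unit vectors $m\in e_UW$ and $m'\in e_VW$ with $\langle m,m'\rangle=\cos\theta_W=\sqrt z$. Then $e_Um'=\sqrt z\,m$ and $e_Vm=\sqrt z\,m'$. The eigenvector in (2) is $m+m'$, and the eigenvectors in (3) are $(m,\pm m')$.
\end{proof}

\subsection{Coset graphs}

Suppose that $G$ is finite, that $U\cap V=1$, and that $|U|=|V|=q$. The \emph{coset graph} of $(G,U,V)$ has vertex set $G/U\sqcup G/V$, and one edge $\{gU,gV\}$ for each $g\in G$. It is a simple $q$-regular bipartite graph.

\begin{lemma}\label{lem:coset}
Apart from $0$ and $\pm q$, the eigenvalues of the coset graph are the numbers $\pm q\sqrt z$ for $z\in Z(\Hc(G);U,V)$.
\end{lemma}

\begin{proof}
The space of functions on the vertices is $\Hc(G)^U\oplus\Hc(G)^V$. The neighbours of $gU$ are the cosets $guV$ for $u\in U$, and similarly for $gV$. The adjacency operator is thus $q$ times the operator in Lemma \ref{lem:dihedral}(3).
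\end{proof}

\begin{remark}
In the language of \cite{CMO}, the triple $(U,1,V)$ is a virtual Iwahori decomposition of $G$. The block of the adjacency operator from $G/U$ to $G/V$ is $q$ times the standard intertwining operator, and its image is the induced representation $\pind_{U,V}(\C)$.
\end{remark}

\section{The graphs $D(k,q)$ and the Iwahori subgroup}\label{sec:model}

In this section we realise $D(k,q)$ inside a coset graph.

Let $\Jf\subset M_2(R)$ be the non-unital algebra of matrices that are strictly upper triangular modulo $t$, so that $\Delta=\Sigma\cap(1+\Jf)$. In terms of the matrix units $E_{ij}$, put
\[
X=E_{12},\qquad Y=-tE_{21},\qquad B_2=YX-XY=t(E_{11}-E_{22}),
\]
and for $j\geq1$ put
\[
B_{4j-1}=-t^{j+1}E_{21},\qquad B_{4j}=t^jE_{12},\qquad B_{4j+1}=-t^{j+1}E_{22},\qquad B_{4j+2}=t^{j+1}E_{11}.
\]
We have $X^2=Y^2=0$, and the nonempty alternating words in $X$ and $Y$ form an $\F_q$-basis of $\Jf$. For $n\geq3$ the two words of length $n$ are $B_{2n-3}$ and $B_{2n-2}$, up to sign. Thus $X,Y,XY,B_2,B_3,\ldots$ is also a basis.

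For $k\geq2$ let $\Jf_k$ be the span of the $B_i$ with $i>k$. This subspace lies between two consecutive powers of $\Jf$, so it is an ideal, and $\Jf/\Jf_k$ is a finite nilpotent algebra. We obtain a finite group
\[
G_k=1+\Jf/\Jf_k
\]
and a homomorphism $\Delta\to G_k$. The subgroups $U_1=1+\F_qX$ and $V_1=1+\F_qY$ embed in $G_k$, where they intersect trivially. Since $\Jf_k$ contains $t^nM_2(R)$ for large $n$, every representation of $G_k$ pulls back to a congruence representation of $\Delta$.

\begin{proposition}\label{prop:model}
The graph $D(k,q)$ is isomorphic to a union of connected components of the coset graph of $(G_k,U_1,V_1)$.
\end{proposition}

\begin{proof}
To a point $p$ and to a line $l$ we attach the elements
\[
P(p)=1+p_1Y+\sum_{i=2}^kp_iB_i\qquad\text{and}\qquad Q(l)=1+l_1X+\sum_{i=2}^kl_iB_i
\]
of $G_k$. The coefficient of $X$ in $P(p)(1+cX)$ is $c$. So the coset $P(p)U_1$ determines $P(p)$, and hence $p$. In the same way $Q(l)V_1$ determines $l$.

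Matrix multiplication gives $B_2X=B_4$ and $B_2Y=-B_3$, and for $i\geq3$ it gives
\[
(B_iX,\ B_iY)=\begin{cases}(B_{i+2},\ 0)& i\equiv2,3\bmod4,\\ (0,\ -B_{i+2})& i\equiv0,1\bmod 4.\end{cases}
\]
Computing modulo $\Jf_k$, we therefore have
\begin{align*}
Q(l)(1+p_1Y)-P(p)(1+l_1X)
&=-p_1l_1B_2+\sum_{i=2}^k\big((l_i-p_i)B_i+p_1l_iB_iY-l_1p_iB_iX\big)\\
&=\sum_{i=2}^k\big(l_i-p_i-c_i(p,l)\big)B_i.
\end{align*}
If $p$ is adjacent to $l$ then this vanishes by \eqref{eq:D}, so the cosets $P(p)U_1$ and $Q(l)V_1$ meet. We have thus defined an injective homomorphism from $D(k,q)$ to the coset graph. Both graphs are $q$-regular, so it is an isomorphism onto a union of components.
\end{proof}

\section{The operator $z_M$ and the Bruhat--Tits tree}\label{sec:tree}

We first state Drinfeld's theorem in the form that we need, and then use it to prove Theorems \ref{thm:angles} and \ref{thm:main}.

\subsection{Review of Drinfeld's theorem}

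Let $F=\F_q(t)$, $F_\infty=\F_q((t^{-1}))$ and $\oo=\F_q[[t^{-1}]]$. Let $\Tree$ be the $(q+1)$-regular tree whose vertices are the homothety classes of $\oo$-lattices in $F_\infty^2$; see \cite[Chapter II]{Serre}. The group $\Sigma$ acts on $\Tree$ with finite stabilisers, and it preserves each of the two colour classes of vertices.

Let $\Lambda$ be one of the groups $\Sigma$, $\Delta$ or $\Sigma_f$, and let $M$ be a representation of $\Lambda$. We write $L^2(\Lambda;M)$ for the Hilbert space of $\Lambda$-equivariant functions $\Phi$ from the vertices of $\Tree$ to $M$ such that
\[
\|\Phi\|^2=\sum_{x\in\Lambda\backslash\Tree}\frac{\|\Phi(x)\|^2}{|\Lambda(x)|}<\infty.
\]
The weights $|\Lambda(x)|^{-1}$ have finite sum. The formula $(T\Phi)(x)=\sum_{y\sim x}\Phi(y)$ defines a bounded self-adjoint operator $T$ on this space.

\begin{theorem}[{Drinfeld \cite{Drinfeld}; cf.\ \cite{Mor1}}]\label{thm:Drinfeld}
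Let $f\in R$ be nonconstant. On the orthogonal complement in $L^2(\Sigma_f;\C)$ of the indicator functions of the two colour classes, the operator $T$ has norm at most $2\sqrt q$.
\end{theorem}

We recall how this is read off from the adelic statement. Let $\mathbb A$ be the ring of adeles of $F$, and let $K_f$ be the principal congruence subgroup of level $f$ in $\GL_2(\widehat R)$. Then $\Sigma_f\backslash\Tree$ is one of the finitely many components of
\[
\GL_2(F)\backslash\GL_2(\mathbb A)/K_f\GL_2(\oo)F_\infty^\times ,
\]
and $T$ is the Hecke operator at $\infty$. The $L^2$-space of this double quotient is the sum of a cuspidal part, a continuous part, and the span of the functions $\chi\circ\det$; see \cite{MW1, MW2}. On the cuspidal part $\|T\|\leq2\sqrt q$ by \cite{Drinfeld}. The continuous part is an integral of representations induced from unitary characters, and so it satisfies the same bound. The functions $\chi\circ\det$ are constant on each colour class of each component.

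\begin{corollary}\label{cor:vector}
Let $\Lambda$ be $\Sigma$ or $\Delta$, and let $M$ be a congruence representation of $\Lambda$ with $M^\Lambda=0$. Then $T$ has norm at most $2\sqrt q$ on $L^2(\Lambda;M)$.
\end{corollary}

\begin{proof}
Choose $f$ such that $\Sigma_f$ lies in $\Lambda$ and acts trivially on $M$. The inclusion
\[
L^2(\Lambda;M)\subseteq L^2(\Sigma_f;M)=L^2(\Sigma_f;\C)\otimes M
\]
commutes with $T$ and multiplies squared norms by $[\Lambda:\Sigma_f]$. For $\Phi\in L^2(\Lambda;M)$, the weighted sum of $\Phi$ over either colour class of $\Sigma_f\backslash\Tree$ is a $\Lambda$-invariant vector, and is therefore zero. So Theorem \ref{thm:Drinfeld} applies to each coordinate of $\Phi$.
\end{proof}

\subsection{The estimate for angles}

For $j\in\Z$ let $x_j$ be the class of the lattice $t^{j-1}\oo\oplus\oo$, and put $y_j=x_{1-j}$. These vertices form a line
\[
\cdots\ \sim\ y_2\ \sim\ y_1\ \sim\ x_1\ \sim\ x_2\ \sim\ \cdots
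\]
in $\Tree$. Note that $x_0=y_1$ and $y_0=x_1$.

\begin{lemma}\label{lem:line}
In the following statements $j$ ranges over the positive integers.
\begin{enumerate}[\rm(1)]
\item $\Delta(x_j)=U_j$ and $\Delta(y_j)=V_j$.
\item The neighbours of $x_j$ are $x_{j+1}$ and the $q$ elements of the orbit $U_jx_{j-1}$. The neighbours of $y_j$ are $y_{j+1}$ and the $q$ elements of $V_jy_{j-1}$.
\item The $x_j$ and the $y_j$ form a set of representatives for the $\Delta$-orbits of vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
For $i\in\Z$, a matrix $g\in\Sigma$ fixes $x_i$ if and only if its diagonal entries are constant, $\deg g_{12}\leq i-1$, and $\deg g_{21}\leq1-i$. For $g\in\Delta$ the diagonal entries are congruent to $1$ modulo $t$, and $t$ divides $g_{21}$. This gives (1).

By (1), the group $U_j$ fixes $x_j$ and $x_{j+1}$, and the stabiliser of $x_{j-1}$ in $U_j$ has index $q$. This accounts for all $q+1$ neighbours of $x_j$. The same argument applies to $y_j$, proving (2).

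It follows from (2) that the union of the $\Delta$-orbits of the $x_j$ and the $y_j$ is closed under taking neighbours. Hence it contains every vertex. The vertices $x_1,x_2,\ldots$ lie in distinct $\Sigma$-orbits by \cite[II.1.6]{Serre}, and $y_j=wx_{j+1}$ for $w=\mat0{-1}10$. To prove (3) it remains to see that $x_{j+1}$ and $y_j$ lie in distinct $\Delta$-orbits. The stabiliser $\Sigma(x_{j+1})$ is upper triangular, so every element of $w\Sigma(x_{j+1})$ has upper-left entry $0$. No such element lies in $\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:angles}]
Both idempotents act as the identity on $M^\Delta$, so we may assume that $M^\Delta=0$. By Lemma \ref{lem:line}, an equivariant function $\Phi$ is given by an arbitrary choice of vectors $\Phi(x_j)\in M^{U_j}$ and $\Phi(y_j)\in M^{V_j}$ for $j\geq1$. Both $x_j$ and $y_j$ have weight $q^{-j}$, and
\begin{equation}\label{eq:T}
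(T\Phi)(x_j)=\Phi(x_{j+1})+q\,e_{U_j}\Phi(x_{j-1}),\qquad
(T\Phi)(y_j)=\Phi(y_{j+1})+q\,e_{V_j}\Phi(y_{j-1}).
\end{equation}

Let $z\in Z(M;U_a,V_b)$. By Lemma \ref{lem:dihedral}(1) there are unit vectors $m\in M^{U_a}$ and $m'\in M^{V_b}$ with $\langle m,m'\rangle=\sqrt z$. For $j\geq1$ put
\[
\alpha_j=\frac{\max(a+1-j,\,0)}{\sqrt{a(a+1)}},\qquad \beta_j=\frac{\max(b+1-j,\,0)}{\sqrt{b(b+1)}},
\]
and define $\Phi$ by
\[
\Phi(x_j)=q^{j/2}\alpha_j\,m,\qquad \Phi(y_j)=q^{j/2}\beta_j\,m'.
\]
This choice is permitted, since $\alpha_j\neq0$ only when $U_j\subseteq U_a$, and $\beta_j\neq0$ only when $V_j\subseteq V_b$. Using \eqref{eq:T} we find
\[
\|\Phi\|^2=\sum_{j\geq1}(\alpha_j^2+\beta_j^2),\qquad
\langle T\Phi,\Phi\rangle=2q\,\alpha_1\beta_1\sqrt z+2\sqrt q\sum_{j\geq1}(\alpha_j\alpha_{j+1}+\beta_j\beta_{j+1}).
\]
Corollary \ref{cor:vector} gives $\langle T\Phi,\Phi\rangle\leq2\sqrt q\,\|\Phi\|^2$, which rearranges to
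\[
\alpha_1\beta_1\sqrt{qz}\ \leq\ \sum_{j\geq1}\alpha_j(\alpha_j-\alpha_{j+1})+\sum_{j\geq1}\beta_j(\beta_j-\beta_{j+1}).
\]
The first sum on the right is $(1+2+\cdots+a)/(a(a+1))=\frac12$, and likewise the second is $\frac12$. Hence $qz\leq(\alpha_1\beta_1)^{-2}=(1+\frac1a)(1+\frac1b)$.
\end{proof}

\subsection{Application to the graphs $D(k,q)$}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\lambda\neq0,\pm q$ be an eigenvalue of $D(k,q)$. By Proposition \ref{prop:model} it is an eigenvalue of the coset graph of $(G_k,U_1,V_1)$. By Lemma \ref{lem:coset},
\begin{equation}\label{eq:lambda}
|\lambda|=q\sqrt z\qquad\text{for some } z\in Z(\Hc(G_k);U_1,V_1).
\end{equation}
Since $\Hc(G_k)$ is a congruence representation of $\Delta$, Theorem \ref{thm:angles} gives $z\leq4/q$. Thus $|\lambda|\leq2\sqrt q$.
\end{proof}

\begin{example}
Ustimenko's graphs $A(n,q)$ are defined like $D(n,q)$, but with the equations $l_i-p_i=l_1p_{i-1}$ for even $i$ and $l_i-p_i=p_1l_{i-1}$ for odd $i$. We have $A(2,q)=D(2,q)$. For $n\geq3$, projection onto the coordinates numbered $1,2,3,5,7,\ldots,2n-3$ is a covering map $D(2n-3,q)\to A(n,q)$. Eigenfunctions pull back along coverings, so the eigenvalues of $A(n,q)$ other than $\pm q$ also have absolute value at most $2\sqrt q$.
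\end{example}

\section{Case study: the two ends of the towers}\label{sec:sharp}

In this section we show that Theorem \ref{thm:angles} is sharp at $a=b=1$, and also in the limit $a,b\to\infty$. Cubic exponential sums are known to occur in the spectrum of $D(4,q)$ \cite{MSW}. The one that we need can be exhibited directly.

\begin{proposition}
Let $q=r^2$, where $r>2$ is a prime power with $r\equiv2\bmod3$. Then $\lambda(k,q)=2\sqrt q$ for every $k\geq4$.
\end{proposition}

\begin{proof}
Define an $\F_q$-valued function $h$ on points and on lines by
\[
h(p)=-p_1^3+3(p_1p_2+p_3-p_4),\qquad h(l)=l_1^3+3(l_1l_2+l_3-l_4).
\]
If $p$ is adjacent to $l$, then \eqref{eq:D} gives
\[
h(l)-h(p)=l_1^3+p_1^3+3(l_1+p_1)(l_2-p_2)=(l_1+p_1)^3.
\]
Let $\psi$ be a nontrivial additive character of $\F_q$ that is trivial on $\F_r$. The neighbours of a vertex are parametrised by their first coordinates. So $\psi\circ h$ is an eigenfunction, with eigenvalue $\sum_x\psi(x^3)=\sum_x\psi(-x^3)$.

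This eigenvalue is the sum of the Gauss sums $\sum_{y\neq0}\chi(y)\psi(y)$ over the two cubic characters $\chi$ of $\F_q^\times$. Each such $\chi$ is trivial on $\F_r^\times$, because $3\nmid r-1$. The sum of $\psi$ over a coset of $\F_r^\times$ is $r-1$ for the trivial coset, and $-1$ for every other coset. The values of $\chi$ on the nontrivial cosets add up to $-1$. Each Gauss sum is therefore equal to $r$, and the eigenvalue is $2r=2\sqrt q<q$. Theorem \ref{thm:main} gives the opposite inequality.
\end{proof}

\begin{example}
The closures $U_\infty$ and $V_\infty$ of $\bigcup_aU_a$ and $\bigcup_bV_b$ in $\SL_2(\F_q[[t]])$ are the outer factors of an Iwahori decomposition of the closure of $\Delta$. The middle factor is the abelian group of diagonal matrices congruent to $1$ modulo $t$. If $\chi$ is a smooth character of this factor, then $M=\pind_{U_\infty,V_\infty}(\chi)$ is irreducible, and the operator $z_M$ for the pair $(U_\infty,V_\infty)$ is the scalar $1/\dim M$. See \cite[Theorem 2.20 and Remark 2.14]{CMO}, where these facts are recalled from \cite{Dat, Crisp}. Letting $a,b\to\infty$ in Theorem \ref{thm:angles} bounds this scalar by $1/q$ when $M$ is nontrivial.

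That value is attained. The image of $\Delta$ in $G_2$ is a Heisenberg group of order $q^3$, in which every $U_a$ has the same image as $U_1$, and every $V_b$ the same image as $V_1$. In a Schr\"odinger representation $M$ on the functions on $\F_q$, the two spaces of invariants are spanned by a constant function and by a delta function. Thus $Z(M;U_a,V_b)=\{1/q\}$ for all $a$ and $b$.
\end{example}

\section{Small fields and thin subgroups}\label{sec:thin}

In this section we prove Theorem \ref{thm:thin} and Corollary \ref{cor:expanders}. The main step is a bound for a sum of squares of matrix coefficients. Its terms are nonnegative, so the bound persists when the sum is restricted to a subgroup.

\begin{lemma}\label{lem:moment}
Let $M$ be an irreducible congruence representation of $\Sigma$ of dimension $d$. For every unit vector $m\in M$ and every $n\geq1$,
\[
\sum_{\gamma\in\Sigma,\ \deg\gamma=n}|\langle\gamma m,m\rangle|^2\ \leq\ 4nq^{n+3}+\frac{2q^{2n+3}}{d}.
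\]
\end{lemma}

\begin{proof}
The stabiliser $H=\Sigma(x_1)=\SL_2(\F_q)$ has order less than $q^3$. By the theory of elementary divisors, the distance from $x_1$ to $\gamma x_1$ is $2\deg\gamma$. The set of elements of degree $n$ is therefore stable under left and right multiplication by $H$, and its size is at most $|H|(q+1)q^{2n-1}\leq2q^{2n+3}$.

Let $N$ be the space of traceless endomorphisms of $M$, with the Hilbert--Schmidt inner product and the conjugation action of $\Sigma$. This is a congruence representation, and $N^\Sigma=0$ by Schur's lemma. Let $\xi\in N$ be the orthogonal projection onto $\C m$ minus $d^{-1}$ times the identity. Then $\|\xi\|\leq1$ and
\[
\langle\gamma\xi,\xi\rangle=|\langle\gamma m,m\rangle|^2-d^{-1}.
\]
So it is enough to prove that $\sum_{\deg\gamma=n}\langle\gamma\xi,\xi\rangle\leq4nq^{n+3}$.

Let $T_r$ be the operator on $L^2(\Sigma;N)$ that sums over the vertices at distance $r$. We have $T_1=T$, $T_2=T^2-(q+1)$, and $T_{r+1}=TT_r-qT_{r-1}$ for $r\geq2$. Hence $T_r=h_r(T)$, where the polynomial $h_r$ is given by
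\[
h_r(2\sqrt q\cos\theta)=q^{r/2}\,\frac{\sin((r+1)\theta)-q^{-1}\sin((r-1)\theta)}{\sin\theta}.
\]
By Corollary \ref{cor:vector} the spectrum of $T$ lies in $[-2\sqrt q,2\sqrt q]$. It follows that $\|T_r\|\leq2rq^{r/2}$.

Let $\Phi\in L^2(\Sigma;N)$ be supported on the orbit of $x_1$, with $\Phi(x_1)=e_H\xi$. Then $\|\Phi\|^2\leq|H|^{-1}$, and
\[
\langle T_{2n}\Phi,\Phi\rangle=\frac1{|H|^2}\sum_{\deg\gamma=n}\langle\gamma e_H\xi,e_H\xi\rangle=\frac1{|H|^2}\sum_{\deg\gamma=n}\langle\gamma\xi,\xi\rangle.
\]
The last sum is therefore at most $|H|\cdot\|T_{2n}\|\leq4nq^{n+3}$.
\end{proof}

The next lemma is standard, but we include a proof that covers characteristic two.

\begin{lemma}\label{lem:finite}
For each $d$, the group $\Sigma$ has only finitely many isomorphism classes of congruence representations of dimension at most $d$.
\end{lemma}

\begin{proof}
Let $e=2\cdot d!$ and $g=(t^e-1)((t+1)^e-1)\in R$. We show that every such representation $M$ is trivial on $\Sigma_{g^2}$. We may regard $M$ as a representation of some $\SL_2(R/fR)$. This group is the product of the groups $\SL_2(R')$ over the local factors $R'$ of $R/fR$. Fix one factor. We must show that the matrices in $\SL_2(R')$ congruent to $1$ modulo $g^2R'$ act trivially.

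At least one of $t$ and $t+1$ is a unit $u$ of $R'$. The matrix $\diag(u,u^{-1})$ permutes the characters of the upper unitriangular subgroup that occur in $M$. There are at most $d$ of these, so its $d!$-th power fixes each of them. Hence $\mat1b01$ acts trivially for all $b\in(u^e-1)R'$, and in particular for all $b\in gR'$. In the same way, $\mat10c1$ acts trivially for all $c\in gR'$.

If $g$ is a unit of $R'$ then these matrices generate $\SL_2(R')$, and we are done. Otherwise we use the factorisation
\[
\begin{bmatrix}s&b\\c&*\end{bmatrix}=\begin{bmatrix}1&0\\c/s&1\end{bmatrix}\begin{bmatrix}s&0\\0&s^{-1}\end{bmatrix}\begin{bmatrix}1&b/s\\0&1\end{bmatrix},
\]
which holds in $\SL_2(R')$ whenever $s$ is a unit. Applied to $\mat1b01\mat10c1$ with $b,c\in gR'$, it shows that $\diag(s,s^{-1})$ acts trivially for every $s\in1+g^2R'$. Applied next to an arbitrary matrix congruent to $1$ modulo $g^2R'$, it shows that this matrix acts trivially.
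\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:thin}]
Suppose that no such $\varepsilon$ exists. Then there are irreducible congruence representations $M_i$, and unit eigenvectors $m_i\in M_i$ of $|S|^{-1}\sum_s s$, whose eigenvalues $\mu_i<1$ tend to $1$. By Lemma \ref{lem:finite}, only finitely many eigenvalues occur in representations of bounded dimension. Hence $\dim M_i\to\infty$.

We have
\[
\sum_{s\in S}\|sm_i-m_i\|^2=2|S|(1-\mu_i)\longrightarrow0,
\]
and so $\langle\gamma m_i,m_i\rangle\to1$ for each fixed $\gamma\in\Gamma$. Apply Lemma \ref{lem:moment} to $m_i$, discard the terms with $\gamma\notin\Gamma$, and let $i\to\infty$. We find that $\Gamma$ has at most $4nq^{n+3}$ elements of degree $n$, for every $n\geq1$. This contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:expanders}]
Let $q\geq3$, and let $\Gamma$ be generated by the multiset $S=U_1\sqcup V_1$. By Lemma \ref{lem:line}, the $\Gamma$-translates of the edge $\{x_1,y_1\}$ form a $q$-regular subgraph of $\Tree$. This subgraph has at least $q(q-1)^{2n-1}$ vertices at distance $2n$ from $x_1$. They have the same colour as $x_1$, so they lie in $\Gamma x_1$. Thus $\Gamma$ has at least $(q-1)^{2n}$ elements of degree $n$. Since $(q-1)^2>q$, Theorem \ref{thm:thin} applies to the operator $\frac12(e_{U_1}+e_{V_1})$, and gives some $\varepsilon\in(0,\frac12)$.

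Every congruence representation $M$ of $\Delta$ embeds in the restriction of a congruence representation of $\Sigma$, namely the one induced from $M$. By Lemma \ref{lem:dihedral}(2), every $z\in Z(M;U_1,V_1)$ therefore satisfies $\frac12(1+\sqrt z)\leq1-\varepsilon$. Now \eqref{eq:lambda} gives
\[
\lambda(k,q)\leq(1-2\varepsilon)q\qquad\text{for all }k.
\]
The number of vertices of $CD(k,q)$ tends to infinity with $k$, because the girth does. This proves the first assertion.

We use this bound for $q=3,4$, and Theorem \ref{thm:main} for $q\geq5$. Together they give an absolute constant $c>0$ such that $\lambda(k,q)\leq q(q-1)^{-c}$ for all $k\geq2$ and all $q\geq3$. The graph $CD(k,q)$ is connected and bipartite, so its eigenvalues $\pm q$ are simple. Take two vertices, and an integer $n\geq1$ with the same parity as the distance between them. By the spectral theorem, the number of walks of length $n$ between them is at least
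\[
\frac{2q^n}{N}-\lambda(k,q)^n,
\]
which is positive as soon as $(q-1)^{cn}\geq N$. The diameter is therefore at most
\[
c^{-1}\log_{q-1}N+2\ \leq\ (c^{-1}+2)\log_{q-1}N. \qedhere
\]
\end{proof}

\end{document}
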